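# Quadruples and long patterns of sums of two squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every admissible quadruple of shifts there are infinitely many $n$ such that $n+h_1,\dots,n+h_4$ are all sums of two squares. This is the first open case of a conjecture of Freiberg, Kurlberg and Rosenzweig, and it extends Hooley's 1973 theorem on triples. We also prove that, for a large class of moduli, every admissible residue pattern of every length occurs among consecutive sums of two squares.

## 1. Introduction

Let $\mathbb E=\{x^2+y^2:x,y\in\mathbb Z\}$. A set of integers $\{h_1,\dots,h_k\}$ is *admissible* if for every prime $p$ there is $t\in\mathbb Z_p$ such that each $t+h_i$ is a nonzero sum of two squares in $\mathbb Q_p$. This is equivalent to positivity of the singular series of Freiberg, Kurlberg and Rosenzweig. They conjectured [FKR, §2.1] that infinitely many translates of any admissible set lie in $\mathbb E$.

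The case $k=3$ was a question of Littlewood, settled by Hooley [H]. The conjecture is recorded in [FKR] as open for $k\ge4$. Particular longer tuples, such as $\{0,1,2,4,5\}$, were treated by Choudhry and Maji [CM]. We settle $k=4$.

Write $\nu_p$ for the $p$-adic valuation. Call a quadruple *exceptional* if it can be numbered so that, for some $e$,
$$\nu_2(h_1-h_3)=e,\qquad \nu_2(h_1-h_2)=e+2,\qquad \nu_2(h_3-h_4)=e+3 .$$

**Theorem A.** *For every admissible quadruple there are infinitely many $n$ with $n+h_1,\dots,n+h_4\in\mathbb E$. If the quadruple is not exceptional, there is $T\in\mathbb Z[m]$ of degree 8 all of whose values are such $n$. In that case there are $\gg X^{1/8}$ such $n\le X$.*

A residue class is *admissible* if it meets $\mathbb E$. One expects every finite sequence of admissible classes modulo $q$ to occur infinitely often among consecutive elements of $\mathbb E$. For primes $q\equiv1\pmod 4$ there are conjectural asymptotics [DDNS].

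Kimmel and Kuperberg [KK1] proved infinitude for patterns of length three. They also proved it for patterns $a,\dots,a,b,\dots,b$ with $q$ odd and $(ab,q)=1$, and noted that no other pattern of length at least four was known to occur infinitely often. Their sequel [KK2] gives positive density results for such two-block patterns.

**Theorem B.** *Let $a_1,\dots,a_k$ be admissible classes modulo $q$, with $k$ arbitrary. Suppose that for each $p^e\,\|\,q$ with $p\not\equiv1\pmod4$, the $a_j$ take at most three values modulo $p^e$. Then there are $\gg X^{1/4}$ runs of $k$ consecutive elements of $\mathbb E$ below $X$ whose residues are $a_1,\dots,a_k$, in this order.*

This contains both infinitude theorems of [KK1]. It gives **every admissible pattern of every length** when $q$ divides 12 times a product of primes $\equiv1\pmod4$, and so for all the moduli of [DDNS]. We do not settle the tuples conjecture for $k\ge5$, or the pattern problem for all moduli.

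**Method.** Kikteva [K] found a substitution that makes $X^2+Y^3+Z^3$ independent of a variable, although no nonzero locally nilpotent derivation annihilates this polynomial. Geometrically, her substitution restricts a plane cubic to a tangent line, where it becomes a square times a linear function. A quadratic change of variable then makes the linear function a square.

We apply these two steps to $X^2+Y^2-F(u)$, with $F$ quartic, using tangent parabolas. Tangency handles three shifts, and the quadratic change of variable handles the fourth. The main work is to make the resulting polynomial take integer values. For this we use primes represented by linear forms, in the manner of [HSW]. Related constructions for values of a single polynomial appear in [I] and [GA].

## 2. Notation and the basic identity

Primes $p\equiv1\pmod4$ are *split*, and primes $p\equiv3\pmod4$ are *inert*. "Non-split" means inert or equal to 2.

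For a place $w$, let $N_w$ be the group of nonzero sums of two squares in $\mathbb Q_w$. We call its elements *norms*. The group $N_w$ is:

- all of $\mathbb Q_p^*$ at a split prime;
- the elements of even valuation at an inert prime;
- $2^{\mathbb Z}(1+4\mathbb Z_2)$ at 2;
- $\mathbb R_{>0}$ at infinity.

A nonzero rational number fails to be a norm at an even number of places. If it is a norm everywhere, it is a sum of two rational squares. An integer that is a sum of two rational squares lies in $\mathbb E$.

For parameters $P,Q$ put
$$F(u)=(u^2+P)^2+4Qu,\qquad \phi(\zeta)=4\zeta^4-4P\zeta^2+Q^2/\zeta^2 .$$
Expanding gives
$$F(u)+\phi(\zeta)=(u^2+P-2\zeta^2)^2+(2\zeta u+Q/\zeta)^2. \tag{1}$$
Thus the parabola $X=u^2+P-2\zeta^2$ is tangent to the curve $X^2=F(u)+\phi(\zeta)$. On the limiting parabola $X=u^2+P$, the function $F(u)+h-X^2$ is linear in $u$ for every $h$.

## 3. A family of octics

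Fix distinct integers $h_1,\dots,h_4$. Let $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ have distinct nonzero squares $y_i=\zeta_i^2$. Define $A,B,C$ by
$$Ay_i^2+By_i+C=h_i\qquad(i=1,2,3).$$
In particular,
$$A=\frac1{y_1-y_2}\left(\frac{h_3-h_1}{y_3-y_1}-\frac{h_3-h_2}{y_3-y_2}\right). \tag{2}$$
Call such a $\zeta$ *regular* if $A\ne0$.

Let $\sigma_1=y_1+y_2+y_3$ and $\sigma_2=y_1y_2+y_1y_3+y_2y_3$. For regular $\zeta$ and a parameter $\theta$ with $\theta(1+\theta^2)\ne0$, put
$$\beta=\frac{A}{4(1+\theta^2)},\qquad P=-\theta^2\sigma_1-(1+\theta^2)\frac BA,\qquad Q=2\theta\zeta_1\zeta_2\zeta_3 .$$
Since $Q^2/y_i=4\theta^2(y_i^2-\sigma_1y_i+\sigma_2)$, we have $\phi(\zeta_i)=4\theta^2\sigma_2+(h_i-C)/\beta$. Define
$$t(u)=\beta\bigl(F(u)+4\theta^2\sigma_2\bigr)-C,\qquad L(u)=4Qu+4\theta^2\sigma_2+\frac{h_4-C}{\beta}.$$
Then
$$t(u)+h_i=\beta\bigl(F(u)+\phi(\zeta_i)\bigr)\quad(i\le3),\qquad t(u)+h_4=\beta\bigl((u^2+P)^2+L(u)\bigr). \tag{3}$$
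The polynomials $t$ and $L$ are unchanged if we permute the three pairs $(\zeta_i,h_i)$. They are also unchanged if we change the signs of two of the $\zeta_i$.

Call $(\zeta,\theta)$ *soluble at $p$* if some $u\in\mathbb Q_p$ satisfies $t(u)\in\mathbb Z_p$ and $L(u)\in\mathbb Q_p^{*2}$. This is an open condition on $(\zeta,\theta)\in\mathbb Q_p^4$.

**Lemma 1.** *Suppose that $(\zeta,\theta)$ is rational and soluble at every prime, and that $A$ is a sum of two rational squares. Then the polynomial $T$ of Theorem A exists.*

*Proof.* Solve $L(u)=z^2$ for $u$ and substitute into $t$. This gives $T_0\in\mathbb Q[z]$ of degree 8. By (1) and (3), each $T_0(z)+h_i$ with $z\in\mathbb Q$ is a sum of two rational squares.

Let $D$ be a common denominator of the coefficients of $T_0$. By solubility and approximation, there is $z_0\in\mathbb Z[1/D]$ with $T_0(z_0)\in\mathbb Z_p$ for all $p\mid D$. Take $T(m)=T_0(z_0+D^rm)$ with $r$ large. ∎

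## 4. Collinear triples

Let $p$ be non-split. Three norms are *collinear* if they can be written as $b(s^2+c_i^2)$, $i=1,2,3$, with $b,s,c_i\in\mathbb Q_p^*$. Equivalently, they lie in $\tau\Sigma$ for some $\tau$, where
$$\Sigma=\{1+c^2:c\in\mathbb Q_p^*\}.$$
Both $b$ and $\tau$ are then norms. Taking $\tau=p^{2r}x$ with $r$ large gives:

**(C0)** Three norms $x,y,z$ in the same square class are collinear.

A triple of indices $I\subset\{1,2,3,4\}$ is *good at $p$* if there is $t\in\mathbb Z_p$ such that all four numbers $m_i=t+h_i$ are norms and those with $i\in I$ are collinear.

**Lemma 2.** *At an inert prime every triple is good, except possibly when $p=3$ and the three corresponding $h_i$ are pairwise incongruent modulo 3.*

*Proof.* We first show that any three units $x,y,z$ are collinear. If all three are congruent modulo $p$, use (C0). Otherwise consider the projective curve
$$(s^2+c_1^2)/x=(s^2+c_2^2)/y=(s^2+c_3^2)/z .$$
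We need a $\mathbb Q_p$-point with no zero coordinate.

If $x,y,z$ are pairwise incongruent, the reduction is a smooth curve of genus one. It has a point by Hasse's bound. This lifts to infinitely many $\mathbb Q_p$-points, which suffices.

If $x\equiv y\not\equiv z$, the conic $z(s^2+c_1^2)=x(s^2+c_3^2)$ has $p+1\ge4$ points modulo $p$. One of them has $c_1\not\equiv0$. Lift $s$ and $c_3$ to nonzero $p$-adic integers, and solve for $c_1,c_2$ by Hensel's lemma.

We can make all four $m_i$ units unless $p=3$ and the $h_i$ cover all residues. In that case let the triple be $\{i,j,k\}$ with $h_i\equiv h_j$. Take $t=-h_k+9(h_i-h_k)$. The fourth number is then a unit, and (C0) applies to the triple. ∎

**Lemma 3.** *An admissible quadruple that is not exceptional has a triple that is good at 2.*

*Proof.* Write $\nu=\nu_2$. The set $\Sigma$ contains $17$, $65$ and the sets
$$2+8\mathbb Z_2,\qquad 5+32\mathbb Z_2,\qquad \tfrac14(5+8\mathbb Z_2),\qquad 4^{-j}(1+8\mathbb Z_2)\quad(j\ge2).$$
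So $\Sigma$ contains every norm of valuation 1. The norms of any given negative even valuation form two square classes, and $\Sigma$ contains one of them.

Let $x,y,z$ be norms, and put $d=\nu(z)-\nu(x)$. They are collinear in each of the following three cases.

**(C1)** *$\nu(x)=\nu(y)$, and $d$ is either zero or negative and odd.* Choose $\sigma\in\Sigma$ of valuation $d+1$, and take $\tau=z/\sigma$.

**(C2)** *$x/y\equiv1\pmod 8$, and $d$ is either at least 2 or negative and even.*

- For odd $d\ge3$, choose $\tau$ so that $x/\tau\in\Sigma$ has valuation $1-d$.
- For even $d\ge2$, one of $\tau=z/5$ and $\tau=z/17$ works.
- For negative even $d$, use (C0) if $z/x$ is a square, and $\tau=4x/5$ otherwise.

**(C3)** *$x/y\equiv5\pmod 8$ and $d=1$.* Exchanging $x$ and $y$ if necessary, assume $x/y\equiv5\pmod{16}$. One of $\tau=y/17$ and $\tau=y/65$ gives $x/\tau\equiv5\pmod{32}$, and this $\tau$ works.

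We also need a criterion that allows a shift.

**(C4)** *If $\nu(x)<\nu(y)$ and $d$ is negative and even, then $x+w,y+w,z+w$ are collinear norms for some $w$ with $\nu(w)\ge\nu(x)+3$.*

To prove this, scale so that $\nu(x)=0$. For $b\in\{1,5\}$ choose nonzero $c,c'\in\mathbb Z_2$ with $x-y=b(c'^2-c^2)$. They have opposite parities, and $c$ is even exactly when $4\mid y$. Hence there is a nonzero $s\in\mathbb Z_2$ such that $w=b(s^2+c^2)-y$ is divisible by 8. Then
$$y+w=b(s^2+c^2),\qquad x+w=b(s^2+c'^2),\qquad z+w=b(s^2+g),$$
where $g=z/b+c'^2-x/b$. The parity of $c'^2-x/b$ does not depend on $b$. So $2^{-d}g\equiv1\pmod8$ for one of the two choices of $b$, and then $g$ is a nonzero square. This proves (C4).

Now choose $t\in\mathbb Z_2$ with all $m_i=t+h_i$ norms. Number them so that the valuations $e_i=\nu(m_i)$ are nondecreasing. A shift of valuation at least $e_i+2$ keeps $m_i$ a norm of the same valuation.

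Suppose $e_3=e_4$. If $e_3-e_2\le1$, use (C1). Otherwise number the last two so that $m_3-m_4$ is a norm, and shift by $2^r-m_4$ with $r$ large. We may therefore assume $e_3<e_4$.

If $e_3-e_i$ is positive and even for $i=1$ or $2$, apply (C4) to $(m_3,m_4,m_i)$. If not, and $e_2=e_3$, use (C1). In the remaining case $f=e_3-e_2$ is odd and $e_2-e_1$ is even. The possibilities are as follows.

- If $f\ge5$, shift by $2^{e_2+2}$ and apply (C2) to $(m_3,m_4,m_2)$.
- If $e_1<e_2$ and $f=1$, apply (C4) to $(m_2,m_4,m_1)$. The shift keeps $m_3$ a norm.
- If $e_1<e_2$ and $f=3$, shift by $m_2$ and apply (C2) to $(m_3,m_4,m_1)$.
- If $e_1=e_2$ and $m_1/m_2\equiv1\pmod8$, apply (C2) to $(m_1,m_2,m_4)$.
- If $e_1=e_2$ and $m_1/m_2\equiv5\pmod8$, then (C3) applies when $f=1$. When $f=3$ the quadruple is exceptional. ∎

## 5. Local solubility

Consider the following condition at a place $w$:
$$A,\quad \zeta_3\pm\zeta_1,\quad \zeta_3\pm\zeta_2,\quad \zeta_1+\zeta_2,\quad \frac{\zeta_1-\zeta_2}{h_2-h_1}\quad\text{all lie in }N_w. \tag{$*$}$$

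**Lemma 4.** *If $p$ is non-split and $\{1,2,4\}$ is good at $p$, then some $(\zeta,\theta)\in\mathbb Q_p^4$ is soluble at $p$ and satisfies $(*)$.*

*Proof.* Write $m_i=b(s^2+c_i^2)$ for $i=1,2,4$, and $m_3=b(x^2+x'^2)$. Changing the sign of $x$ if necessary, assume $x\ne s$. Rescale $s,c_i,x,x'$ by a common factor, adjusting $b$, so that $s-x=2$. Take
$$\zeta=(\epsilon c_2,\epsilon c_1,1),\qquad\theta=1/(2\epsilon),$$
and let $\epsilon\to0$ subject to $\epsilon(c_1+c_2)\in N_p$.

We have $y_1-y_2=\epsilon^2(h_2-h_1)/b$, so (2) gives $\epsilon^2A\to b$. Hence $(*)$ holds for small $\epsilon$. Also $\beta\to b$, $Q\to0$ and $Q/\zeta_1=c_1$.

The equation $\beta(\phi(\zeta_3)-\phi(\zeta_1))=m_3-m_1$ is linear in $P$. It gives
$$P\to1-\tfrac14(x^2+x'^2-s^2)=s-\tfrac14x'^2 .$$
Take $u=x'/2$, so that $u^2+P\to s$. By (1) and (3), $t(u)+h_1\to m_1$, and therefore $L(u)\to m_4/b-s^2=c_4^2\ne0$. So the pair is soluble for small $\epsilon$. ∎

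For $\{i,j,k\}=\{1,2,3\}$ with $j<k$, put
$$R_i=(h_k-h_4)(\zeta_j-\zeta_i)^2-(h_j-h_4)(\zeta_k-\zeta_i)^2 .$$
Below, $\zeta_i\pm\zeta_j$ always refers to $i\ne j$.

**Lemma 5.** *Let $p$ be odd and let $\zeta\in\mathbb Q_p^3$ be regular.*

(a) *If $p$ is split, then $(\zeta,\theta)$ is soluble for some $\theta$.*

(b) *If $A$, $\theta$, all $\zeta_i$ and all $\zeta_i\pm\zeta_j$ are units, then $(\zeta,\theta)$ is soluble.*

(c) *Let $p>3$ be inert and divide no difference of the $h_i$. Suppose that $A$ and all $\zeta_i\pm\zeta_j$ are units, and that for some $i$ we have $p\mid\zeta_i$ and $p\nmid R_i$. Then $(\zeta,\theta)$ is soluble for some $\theta$.*

*Proof.* Put $E=\zeta_1\zeta_2+\zeta_1\zeta_3+\zeta_2\zeta_3$ and $u_0=\theta(\zeta_1+\zeta_2+\zeta_3)$. Work in $\mathbb Z[\zeta_1,\zeta_2,\zeta_3,B/A][\theta]$ modulo $1+\theta^2$. There $P\equiv\sigma_1$. At $(u_0,\zeta_1)$, the two brackets on the right of (1) become $-2g$ and $2\theta g$, where $g=(\zeta_1+\zeta_2)(\zeta_1+\zeta_3)$. Thus
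$$u_0^2+P\equiv-2E,\qquad F(u_0)+\phi(\zeta_1)\equiv0\pmod{1+\theta^2}. \tag{4}$$
Changing the signs of $\zeta_2,\zeta_3$ replaces $E$ by $2\zeta_2\zeta_3-E$. So we may assume that $E\ne0$ in (a), and that $E$ is a unit in (b).

(a) Let $\iota\in\mathbb Q_p$ satisfy $\iota^2=-1$. By (4), at $\theta=\iota$ the quartic $F+\phi(\zeta_1)$ vanishes at the four points $\iota(\pm\zeta_1\pm\zeta_2\pm\zeta_3)$ having an even number of minus signs. These roots are distinct, hence simple. So for $\theta$ near $\iota$ there is a root $u\in\mathbb Q_p$ near $u_0$. For $\theta\ne\iota$ we get $t(u)=-h_1$, and
$$L(u)=(h_4-h_1)/\beta-(u^2+P)^2\longrightarrow-4E^2\in\mathbb Q_p^{*2}\qquad(\theta\to\iota).$$

(b) Here $B,C\in\mathbb Z_p$. If $1+\theta^2$ is a unit, then $t,L\in\mathbb Z_p[u]$, and we can solve $L(u)=1$ in $\mathbb Z_p$. Otherwise (3) and (4) give $t(u_0)\in\mathbb Z_p$ and $L(u_0)\equiv-4E^2\equiv(2\theta E)^2\pmod p$.

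(c) By symmetry take $i=1$. For nonzero $\theta\in\mathbb Z_p$ we have $t\in\mathbb Z_p[u]$. Modulo $p$ we have $C\equiv h_1$ and $\sigma_2\equiv y_2y_3$. Using (2), we find
$$\frac{L(0)}4\equiv\frac{R_1}{A(y_3-y_2)}\,\theta^2+\frac{h_4-h_1}A\pmod p.$$
Both coefficients are units. The affine conic obtained by setting the right side equal to $z^2$ has at least $p-1$ points, and at most two of them have $z=0$. So $L(0)$ is a nonzero square for some $\theta$. ∎

## 6. Choosing rational parameters

We use the following theorem of Green, Tao and Ziegler [GT1, GT2, GTZ].

> Let $\psi_1,\dots,\psi_n$ be affine-linear forms on $\mathbb Z^2$ with integer coefficients. Suppose their linear parts are pairwise non-proportional and positive on a nonempty open convex cone. If no prime divides all values of $\prod\psi_j$, then the cone contains infinitely many integer points at which all the $\psi_j$ are prime.

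**Lemma 6.** *Let $S$ be a finite set of non-split primes containing 2 and 3. Let $\Lambda_1,\dots,\Lambda_n$, with $n\le5$, be pairwise non-proportional rational binary linear forms, each integral with nonzero reduction at every inert $p\notin S$. For $w\in S\cup\{\infty\}$, let $V_w\subset\mathbb Q_w^2$ be a nonempty open set on which all $\Lambda_j$ are norms, with $V_\infty$ a cone.*

*Then some $z\in\mathbb Q^2$ lies in every $V_w$ and has the following property: at each inert $p\notin S$, the point $z$ is integral and all $\Lambda_j(z)$ are units.*

*Proof.* Form $S'$ by adding to $S$ the prime 5 and the split primes at which some $\Lambda_j$ is non-integral or reduces to zero. At the added primes let $V_p$ be the complement of the lines $\Lambda_j=0$. Choose $z_0\in\mathbb Z[1/S']^2$ lying in $V_p$ for all $p\in S'$.

Let $W$ be a large power of $\prod_{p\in S'}p$, and put $z=z_0+Wm$ with $m\in\mathbb Z^2$. Then $z\in V_p$ for $p\in S'$. Moreover $\Lambda_j(z)=d_j\psi_j(m)$, where $d_j$ is a fixed positive $S'$-unit and $\psi_j$ is an integral affine form with values prime to $S'$. No prime outside $S'$ divides all values of $\prod\psi_j$, since five lines do not cover $\mathbb F_p^2$ for $p\ge7$.

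Apply the theorem in a small subcone of $V_\infty$. We obtain $z\in V_\infty$ with all $\psi_j(m)$ prime. Now $\Lambda_j(z)$ is a norm at every place other than $\psi_j(m)$, hence also at that place. So the prime $\psi_j(m)$ is split. ∎

We now prove Theorem A for an admissible quadruple that is not exceptional.

**Step 1: local data.** Let $S$ consist of $2,3,7$ and the inert primes dividing a difference of the $h_i$. For $p\in S$, let $U_p$ be the open set of regular $\zeta\in\mathbb Q_p^3$ that satisfy $(*)$ and admit a soluble $\theta$.

By Lemma 3, number the shifts so that $\{1,2,4\}$ is good at 2. If this triple is also good at 3, then Lemmas 2 and 4 show that every $U_p$ is nonempty.

Otherwise $h_1,h_2,h_4$ are pairwise incongruent modulo 3. Renumber these three so that $h_4\equiv h_3\pmod 3$. Then $\{1,3,4\}$ is good at 3. Apply Lemma 4 at 3 with the indices 2 and 3 exchanged. The numbers $-1$, $h_2-h_1$ and $h_3-h_1$ are 3-adic units, hence norms, so the resulting point still satisfies $(*)$. Again every $U_p$ is nonempty.

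Let $U_\infty$ be the open cone of regular real $\zeta$ satisfying $(*)$ and $C>h_4$. It contains
$$\zeta=\bigl(\sqrt{1+\delta(h_2-h_1)},\,1,\,2\bigr)$$
for small $\delta>0$, since then $A\sim1/(3\delta)$ and $C\sim4/(3\delta)$.

**Step 2: choice of $\zeta$.** Project the sets $U_w$ to the coordinates $(d_1,d_2)=(\zeta_3-\zeta_1,\zeta_3-\zeta_2)$. Apply Lemma 6 to the forms
$$d_1,\qquad d_2,\qquad (d_2-d_1)/(h_2-h_1).$$
This gives rational $d_1,d_2$. By shrinking the real cone, we may make $d_1/d_2$ avoid any given finite set.

The plane
$$\zeta=(r-\lambda d_1,\ r-\lambda d_2,\ r)$$
meets every $U_w$, at a point with $\lambda=1$. On this plane, (2) reads
$$A\lambda^2\prod_{i<j}(\zeta_i+\zeta_j)=\Lambda,\qquad \Lambda:=\frac{1}{d_2-d_1}\left(\frac{h_3-h_1}{d_1}(\zeta_2+\zeta_3)-\frac{h_3-h_2}{d_2}(\zeta_1+\zeta_3)\right).$$
Also $R_i=\kappa_i\lambda^2$, where $\kappa_i$ is the value of a nonzero quadratic form at $(d_1,d_2)$.

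Consider the five linear forms $\lambda$, $\zeta_i+\zeta_j$ and $\Lambda$ in $(r,\lambda)$. Choose $d_1/d_2$ so that they are pairwise non-proportional and all $\kappa_i\ne0$. By $(*)$, these forms are norms on the preimage of each $U_w$. They are integral with nonzero reduction at inert $p\notin S$. For $\Lambda$, this holds because $\zeta_1+\zeta_3$ and $\zeta_2+\zeta_3$ are independent modulo $p$.

Apply Lemma 6 to these five forms. For this application only, add to $S$ the other inert primes dividing $\kappa_1\kappa_2\kappa_3$. At each added prime let $V_p\subset\mathbb Z_p^2$ be the set where the five forms and the three $\zeta_i$ are units. This set is nonempty because $p\ge11$.

We obtain a rational $\zeta$ lying in every $U_w$. At each inert $p\notin S$:

- $A$ and all $\zeta_i\pm\zeta_j$ are units;
- if $p\mid\zeta_i$, then $p\nmid R_i$.

So $A$ is a norm everywhere. By the definition of $U_p$ and Lemma 5, at every prime there is a nonempty open set of soluble $\theta$.

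**Step 3: choice of $\theta$.** Put $\Delta=(h_4-C)/A$, which is negative. Let $S^*$ consist of $S$ and all primes at which one of $A,\Delta,\zeta_i,\zeta_i\pm\zeta_j$ is not a unit. Let $M$ be a large power of $\prod_{p\in S^*}p$.

By the Chinese remainder theorem there are an $S^*$-unit $\theta_0$ and a reduced class $a\bmod M$ such that $(\zeta,\theta_0m)$ is soluble at all $p\in S^*$ whenever $m\equiv a\pmod M$.

The quadratic character $\chi$ of $\mathbb Q(\sqrt\Delta)$ is odd, and its conductor divides $M$. Choose the sign for which $\chi(\pm a)=1$. By Dirichlet's theorem choose a prime $\ell\equiv\pm a\pmod M$, and put $\theta=\pm\theta_0\ell$.

Then $(\zeta,\theta)$ is soluble at all primes of $S^*$. At $\ell$ we have $t(0)\in\mathbb Z_\ell$, and $L(0)\equiv4\Delta$ is a nonzero square modulo $\ell$. At all other primes Lemma 5(b) applies. Lemma 1 now gives the polynomial $T$. ∎

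## 7. Exceptional quadruples

Translate the shifts and divide by $2^e$. Since $2\mathbb E\subset\mathbb E$, it suffices to treat the case where $h_1-h_3$ is odd, $h_2-h_1=4a$ and $h_4-h_3=8b$, with $a,b$ odd. Put
$$R=2(h_1-h_3)+(2b-2)^2-(2a-1)^2\equiv1\pmod4,$$
$$s=(R+1)/2,\qquad x=(R-1)/2,\qquad D=1+s^2\equiv2\pmod4 .$$
For $m\in\mathbb Z$ define an integer $n$ by
$$2(n+h_1)=(s+m)^2+(2a-1+sm)^2 .$$
Expanding, and using $s^2-x^2=R$, gives
$$2(n+h_2)=(s-m)^2+(2a+1+sm)^2,$$
$$2(n+h_3)=G(m)+(2b-2)^2,\qquad 2(n+h_4)=G(m)+(2b+2)^2,$$
where $G(m)=Dm^2+4asm+x^2$. So it is enough to make $G(m)$ a square infinitely often.

The equation $G(m)=Y^2$ is equivalent to
$$(Dm+2as)^2-DY^2=(2as)^2-Dx^2 .$$
Since $D$ is not a square, $\mathbb Z[\sqrt D]$ has a unit of infinite order and norm 1 that is congruent to 1 modulo $D$. Multiplying $2as+x\sqrt D\ne0$ by its powers gives infinitely many solutions. This completes the proof of Theorem A. ∎

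## 8. Proof of Theorem B

We may assume $q>1$. Now $\beta,P,Q,\zeta_1,\dots,\zeta_k$ are free parameters, and we put
$$n_j(u)=\beta\bigl(F(u)+\phi(\zeta_j)\bigr).$$

**Step 1: local data.** For each $p\mid q$ we find $p$-adic parameters and a value of $u$ such that $\beta\in N_p$, $Q\zeta_1\cdots\zeta_k\ne0$ and $n_j(u)\in a_j+q\mathbb Z_p$ for all $j$.

Suppose $p$ is split, and let $\iota^2=-1$. Take $u=0$, $Q=1$ and $P=2+\iota$. The function $F(0)+\phi(\zeta)$ vanishes at $\zeta=1$, with derivative $-2-8\iota\ne0$. So it takes every value in $p^r\mathbb Z_p$ for large $r$. Take $\beta=p^{-r}$ and choose the $\zeta_j$ accordingly.

Suppose $p$ is non-split. Choose positive $m_1,m_2,m_3\in\mathbb E$ representing all the classes that occur modulo $q\mathbb Z_p$. Let $\eta_1\ne\eta_2$ be Gaussian integers of norms $m_1,m_2$. After multiplication by $\sqrt{-1}\,(\bar\eta_1-\bar\eta_2)$ they have equal real parts. Thus $m_i=b(s^2+c_i^2)$ for $i=1,2$, with $b$ a norm. A small $p$-adic perturbation makes $s,c_1,c_2$ nonzero.

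As in Lemma 4, arrange that $m_3=b(x^2+x'^2)$ with $s-x=2$. Take
$$\beta=b,\qquad u=x'/2,\qquad P=s-u^2,\qquad Q=\epsilon c_1c_2 .$$
By (1), the values of $\beta(F(u)+\phi(\zeta))$ at $\zeta=\epsilon c_2,\ \epsilon c_1,\ 1$ tend to $m_1,m_2,m_3$ as $\epsilon\to0$. Fix a small $\epsilon$, and let each $\zeta_j$ be the appropriate one of these three numbers.

The scaling $(u,\zeta_j,P,Q,\beta)\mapsto(\mu u,\mu\zeta_j,\mu^2P,\mu^3Q,\mu^{-4}\beta)$ preserves the $n_j$. So we may assume $u,\zeta_j,P,Q\in\mathbb Z_p$.

**Step 2: global data.** Fix $\beta=x^2+y^2\ne0$, with $x,y\in\mathbb Z[1/q]$, close to the local values. The congruences of Step 1 then hold whenever the integers $u,P,Q,\zeta_j$ lie in suitable classes modulo a large power $M$ of $q$. We can satisfy the conditions on $\zeta_j$ and $Q$ by taking
$$\zeta_j=d_j\ell_j,\qquad Q=Q_0\ell_1\cdots\ell_k .$$
Here $d_j$ and $Q_0$ are fixed positive integers, each $d_j$ is composed of primes dividing $q$, and the $\ell_j$ are any distinct large primes in prescribed reduced classes modulo $M$. The $n_j(u)$ are then integers congruent to $a_j$ modulo $q$. By (1), they lie in $\mathbb E$.

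For $m\in\mathbb Z$ write $n_1(u)+m=\beta(F(u)+g_m)$. The constants $g_m=\phi(\zeta_1)+m/\beta$ have a common denominator $b_0$ independent of $P$ and the $\ell_j$.

Suppose $g_m=\phi(\zeta)$ with $\zeta$ rational and positive. Then $\zeta^2$ is a root of the integer polynomial
$$b_0(4y^3-4Py^2-g_my+Q^2).$$
By the rational root theorem,
$$\zeta=d\prod_{j\in J}\ell_j,\qquad J\subset\{1,\dots,k\},\quad d\in\mathcal D, \tag{5}$$
where $\mathcal D$ is a finite set of positive rationals independent of $P$ and the $\ell_j$. We may assume that $\mathcal D$ contains the $d_j$.

Choose $\delta>0$ so that no ratio of elements of $\mathcal D$ lies in $(1,1+\delta]$. For large $Y$, the prime number theorem for progressions gives primes $\ell_j$ with
$$Y<\zeta_1<\dots<\zeta_k<(1+\delta)Y .$$
No other number of the form (5) lies in this interval. Indeed, its size forces $|J|=1$, and the choice of $\delta$ then forces $d=d_j$.

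Finally take $P$ in its class modulo $M$, and so negative that $\phi$ is strictly increasing on the finite set (5). Call $m$ *unwanted* if $0<m<n_k-n_1$ and $m$ is none of the constant differences $n_j-n_1$. We have shown that $g_m\notin\phi(\mathbb Q^*)$ for unwanted $m$.

**Step 3: removing the unwanted values.** We combine an argument of Davenport, Lewis and Schinzel [DLS] with the use of auxiliary inert primes, as in [KK1].

Suppose $F+g=\eta\bar\eta$ with $\eta$ a monic quadratic over $\mathbb Q(\sqrt{-1})$. Comparing coefficients, and using $Q\ne0$, gives
$$\eta=u^2+P-2\zeta^2+\sqrt{-1}\,(2\zeta u+Q/\zeta)$$
for some $\zeta\in\mathbb Q^*$. Hence $g=\phi(\zeta)$.

So for unwanted $m$, the polynomial $F+g_m$ has an irreducible factor $G_m$ of odd multiplicity whose root field does not contain $\sqrt{-1}$. Some Galois automorphism fixes a root of $G_m$ and moves $\sqrt{-1}$. By Chebotarev's theorem, $G_m$ has a root modulo infinitely many inert primes $p$.

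For large $p$ this root is simple and is not a root of any other irreducible factor. So there is a class of $u$ modulo $p^2$ on which $\nu_p(G_m(u))=1$. On that class $\nu_p(n_1(u)+m)$ is odd, and hence $n_1(u)+m\notin\mathbb E$.

Choose a different such prime, not dividing $M$, for each unwanted $m$. The Chinese remainder theorem gives an arithmetic progression of $u$ on which $n_1(u)<\dots<n_k(u)$ are consecutive elements of $\mathbb E$ with the required residues. Since the $n_j$ have degree 4, this gives $\gg X^{1/4}$ runs below $X$. ∎
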